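# Asymptotic stability of the one dimensional Coulomb crystal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an infinite chain of equal charges which move on a line under their mutual Coulomb repulsion. We prove that the equally spaced chain is asymptotically stable: small localized perturbations decay at the sharp rate $t^{-1/2}$, and the energy of each phonon mode converges. Here the force has a quadratic term, whereas the decay theory for nearest neighbour chains requires degree larger than four. One ingredient of the proof is a normal form defined by a cutoff in modulation. A second is an algebra of modulated waves, which replaces the missing scaling vector field.

**Contents.** 1. Introduction. 2. An overview of the proof. 3. The fixed time estimates. 4. The normal form expansion. 5. The asymptotic equation. 6. The energy estimates. 7. Wave packets and the long time bounds.

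## 1. Introduction

Identical point charges on a line obey Newton's equations
$$\ddot y_j=\sum_{k\ne j}\frac{\operatorname{sgn}(j-k)}{(y_j-y_k)^2},\qquad j\in\mathbb Z. \tag{1.1}$$
The equilibrium $y_j=j$ is the classical one dimensional Wigner crystal, a standard model for long strings of trapped ions [4, 16, 17]. Conservation of energy keeps a small perturbation small. It does not decide whether the perturbation spreads out, or whether a part of it persists as a solitary wave or a breather. Informally, the answer is as follows.

**Theorem 1.** *Every small localized perturbation of the Coulomb crystal disperses at the linear rate $t^{-1/2}$.*

The problem has three main difficulties:

i) The force is quadratic, while linear waves decay only like $t^{-1/2}$.

ii) No scaling or Lorentz symmetry acts on the lattice sites, so there is no exact vector field.

iii) The speed of sound is infinite. Moreover, each wave generates a nonlocal mean strain, which acts back on it at the critical order.

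### 1.1. The equations for the displacement

We write $y_j=j+q(j)$, and from now on denote the sites by $x\in\mathbb Z$. With $\tau_mv(x)=v(x+m)$, set
$$\delta_m=\frac{\tau_m-1}{m},\qquad A_m=\frac{1+\tau_1+\dots+\tau_{m-1}}m,\qquad \delta_m=A_m\delta_1 .$$
The velocity is $p=\dot q$ and the strain is $r=\delta_1q$. The conserved energy is
$$\mathcal E=\frac12\|p\|_2^2+\sum_{m\ge1}\frac1m\sum_xV(A_mr),\qquad V(y)=\frac{y^2}{1+y}.$$
Equation (1.1) becomes
$$\ddot q+\omega^2(D)q=F:=\sum_{m\ge1}\frac1m\,\delta_m^*G(A_mr),\qquad G(y)=2y-V'(y)=3y^2-4y^3+\cdots, \tag{1.2}$$
where
$$\omega^2(\xi)=4\sum_{m\ge1}\frac{1-\cos m\xi}{m^3}.$$
Our convention is $\hat v(\xi)=\sum_x v(x)e^{-ix\xi}$, and $|\xi|$ denotes the distance to $2\pi\mathbb Z$. The diagonal variable $u=p+i\omega(D)q$ solves $(\partial_t-i\omega(D))u=F$.

### 1.2. Global existence and dispersion

Let $\|v\|_{\ell^{2,1}}=\|\langle x\rangle v\|_2$. The operators $\delta_m,\delta_m^*$ are uniformly bounded on $\ell^{2,1}$, and $\|\delta_mq\|_\infty\le2\|q\|_\infty/m$. Hence, while $\|r\|_\infty\le\frac12$, the force is locally Lipschitz on $\ell^{2,1}$, and $\|F\|_{\ell^{2,1}}\lesssim\|q\|_\infty\|q\|_{\ell^{2,1}}$. Also
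$$\|r\|_2\lesssim\|u\|_2,\qquad |\mathcal E-\tfrac12\|u\|_2^2|\lesssim\|r\|_\infty\|u\|_2^2 .$$
So data of small size $\epsilon$ in $\ell^{2,1}$ give global solutions, with $\|u\|_2\lesssim\epsilon$.

By Lemma 3.1 below, $\omega'$ is a decreasing bijection from $(0,2\pi)$ to $\mathbb R$. For $t>0$ we define the stationary frequency $\xi_*(t,x)$ and the phase $\phi$ by
$$x+t\omega'(\xi_*)=0,\qquad \phi=x\xi_*+t\omega(\xi_*),\qquad\text{so that}\quad d\phi=(\omega(\xi_*),\xi_*).$$

### 1.3. The main result

**Theorem 2.** *There is $\epsilon_0>0$ so that, if $\|(q,p)(0)\|_{\ell^{2,1}}=\epsilon\le\epsilon_0$, then the solution of (1.2) satisfies*
$$\|p(t)\|_\infty+\|r(t)\|_\infty\lesssim\epsilon\langle t\rangle^{-1/2}. \tag{1.3}$$
*Further, there is a continuous function $U\ge0$ on $(0,2\pi)$, with $\int U^2=4\pi\mathcal E$, such that as $t\to\infty$*
$$\big\||\hat u(t)|-U\big\|_{L^2}\to0,\qquad \sup_x\Big|\,t|u(t,x)|^2-\frac{U(\xi_*)^2}{2\pi|\omega''(\xi_*)|}\Big|\to0. \tag{1.4}$$
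*If $\epsilon>0$, then $\liminf t^{1/2}(\|p\|_\infty+\|r\|_\infty)>0$.*

No symmetry is assumed, and the total momentum need not vanish. The proof also shows that each mode undergoes a real nonlinear frequency shift. We do not compute the asymptotics of the resulting phase.

The closest earlier result is due to Mielke and Patz [15], following Stefanov and Kevrekidis [19]. They proved linear decay rates for Fermi–Pasta–Ulam and Klein–Gordon chains whose nonlinearity has degree larger than four. Nearest neighbour chains with a quadratic force carry small solitary waves [5].

Chains with pair potential $|y|^{-\alpha}$, $\alpha>1$, were studied by Ingimarson and Pego [11, 12], who found their long wave limit and constructed solitary waves for $\frac43<\alpha<3$. Wright [20] justified that limit for a range of $\alpha$, over finite long wave times. For the Schrödinger–Poisson–Newton crystal, Komech and Kopylova [14] proved dispersive decay for the linearized flow. We know of no published decay theorem for a one dimensional chain with a quadratic force.

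In the continuum, the critical cubic case goes back to Hayashi and Naumkin [7]. The global results for gravity water waves [13, 2, 10, 1], which are quadratic, use the scaling vector field. We borrow the following techniques:

i) Normal forms are due to Shatah [18]. Removing only part of the quadratic terms, and keeping the rest in paradifferential form, is an idea of Alazard and Delort [2]. Our treatment of the remaining part is a version of the modified energy method of Hunter, Ifrim and Tataru [8].

ii) We use the elliptic-hyperbolic decomposition in the form given by Ai, Ifrim and Tataru [1], together with their observation that a low-high interaction always has an elliptic factor.

iii) Testing by wave packets is due to Ifrim and Tataru [9, 10].

iv) Cutoffs in modulation go back to Bourgain [3]. Expansions in harmonics are classical; for finite chains see Hairer and Lubich [6].

### 1.4. On the role of the long range force

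The following count is heuristic, and is not used below. At a small frequency $\lambda$, localized data produce a strain of size at most $\epsilon\lambda$. The nonlinearity then acts at the rate $\epsilon\lambda^2$. In a nearest neighbour chain dispersion acts at the rate $\lambda^3$, and loses for $\lambda<\epsilon$. In the Coulomb chain it acts at the rate $\lambda|\log\lambda|^{-1/2}$, and always wins. We do not treat potentials other than Coulomb's.

## 2. An overview of the proof

We fix constants $1\gg\kappa\gg\eta>0$ and set $\theta=(1-\kappa)/2$. We also fix $C_0\gg1$, and then $c_0>0$ small depending on $C_0$. Implicit constants may depend on these choices. The constants $C$ in the powers $T^{C\kappa}$, $T^{C\eta}$ are absolute. Let $\ell(\xi)=\log(10/|\xi|)$.

### 2.1. The normal form variables

Take a smooth partition of unity $\varphi_\lambda$ on $(0,2\pi)$, symmetric about $\pi$, and subordinate to Whitney arcs $J_\lambda$. The label $\lambda$ stands both for the arc and for its size. The size is a dyadic number, comparable to the length of the arc and to its distance from $2\pi\mathbb Z$.

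Let $\chi_\lambda$, $\tilde\varphi_\lambda$ be bump functions on slightly larger arcs, with $\chi_\lambda=1$ near $J_\lambda$ and $\tilde\varphi_\lambda=1$ near $\operatorname{supp}\chi_\lambda$. Set $P_\lambda=\varphi_\lambda(D)$, $\tilde P_\lambda=\tilde\varphi_\lambda(D)$ and $P_{\le\lambda}=1-\sum_{\mu>\lambda}P_\mu$.

Let $\chi_0$ be an even bump function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The normal form variables are
$$z_\lambda=Q_\lambda P_\lambda u,\qquad Q_\lambda=\chi_0\Big(\frac{D_t-\omega(D)}{M_\lambda}\Big),\qquad M_\lambda=c_0\lambda\,\ell(\lambda)^{-1/2}.$$
The operator $Q_\lambda$ is a time average along the linear flow, so it commutes with
$$L=x+t\omega'(D)=e^{it\omega(D)}xe^{-it\omega(D)}.$$
Since $Q_\lambda$ involves future times, we work with the truncated problem
$$\ddot q+\omega^2(D)q=\psi F,\qquad\psi=\chi_0(t/R),\qquad1\le R\le\infty. \tag{2.1}$$
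Its energy changes by $O(\epsilon^3)$ in total, so we still have $\|u\|_2\lesssim\epsilon$. We write
$$E_\lambda=(\partial_t-i\omega(D))z_\lambda=Q_\lambda P_\lambda(\psi F).$$

### 2.2. The bootstrap

Let $W_t=1+|x|/\langle t\rangle$. The bootstrap assumptions are that, for all $t\in\mathbb R$,
$$\langle t\rangle^{1/2}\|r\|_\infty+\langle t\rangle^{-\eta}\|W_tr\|_2+\langle t\rangle^{-1/2-\kappa}\|W_tq\|_2\le\epsilon_1, \tag{2.2}$$
and that, for all $\lambda\ge\langle t\rangle^{-1+\eta/2}$,
$$\|Lz_\lambda\|_2\le\epsilon_1\langle t\rangle^\kappa\lambda^{-\theta},\qquad\|z_\lambda\|_\infty\le\epsilon_1\langle t\rangle^{-1/2}\lambda^{1/4},\qquad\|E_\lambda\|_2\le\epsilon_1\langle t\rangle^{\kappa-1}\lambda^{1/4}. \tag{2.3}$$

**Proposition 2.1.** *If (2.2) and (2.3) hold with $\epsilon\le\epsilon_1\ll1$, then they hold with $\epsilon_1$ replaced by $C\epsilon_2$, where $\epsilon_2=\epsilon+\epsilon_1^2$. The constant does not depend on $R$.*

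The proof has four steps.

*1. Normal form expansion* (Section 4). We expand the force in terms of the $z_\lambda$. Each term is a sum of harmonics $e^{ik\phi}$ with slowly varying amplitudes. This structure survives products, and it is all that is needed to apply $L$.

*2. Asymptotic equation* (Section 5). We show that $E_\lambda$ is essentially $i\Theta z_\lambda$, with $\Theta$ real.

*3. Energy estimates* (Section 6). We bound $Lz_\lambda$. The reality of $\Theta$ gives a cancellation in the long waves emitted by short ones.

*4. Wave packet testing* (Section 7). This recovers the sharp pointwise decay.

### 2.3. Conventions

By (2.2) and Duhamel's formula, $\|(q,p)(t)\|_{\ell^{2,1}}\lesssim\epsilon_2\langle t\rangle^C$. This proves Proposition 2.1 for bounded times. By time reversal it remains to consider blocks $t\in[T,2T]$ with $T$ large. On such a block we put
$$\mu_0=T^{-1+\eta},\quad m_0=T^{1-\eta},\quad W=1+|x|/T,\quad a_\lambda=\epsilon_1T^{-1/2}\lambda^{1/4},\quad Y_\lambda=\epsilon_1T^\kappa\lambda^{-\theta}.$$
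Unless stated otherwise, sums over arcs run over $\lambda>\mu_0$, sums over $m$ run over $m\le m_0$, and $\|\cdot\|_p$ includes the supremum over the block. We also use the following notation:

- $\lambda^{a-}$ means $\lambda^a\ell(\lambda)^C$, and $T^{a+}$ means $T^a(\log T)^C$.
- $\nabla=(\partial_t,\delta_1)$.
- $O_W(\beta)$ is a function $v$ with $\|Wv\|_2\lesssim\beta$.
- $I_\lambda=\{(t,x):\xi_*\in\operatorname{supp}\chi_\lambda\}$. In this region $W\lesssim\lambda^{0-}$ and $|d^2\phi|\lesssim\lambda^{1-}/T$.

If $v$ has frequency in $\operatorname{supp}\tilde\varphi_\lambda$, then Poincaré's inequality for $e^{-it\omega}\hat v$ and the definition of $L$ give
$$\|v\|_2\lesssim\lambda\|Lv\|_2,\qquad\|Lv\|_2\lesssim\lambda^{0-}T\|Wv\|_2,\qquad\|Wv\|_2\lesssim\lambda^{0-}\|v\|_2+T^{-1}\|Lv\|_2. \tag{2.4}$$

A *kernel* is a finite measure $K$ on $\mathbb R\times\mathbb Z$. Its moments are $\mathsf m_j=\int|X|^j\,d|K|$, and $\mathsf m_0$ is its *mass*. The basic examples are:

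| Operator | Moments |
|---|---|
| $A_m\tilde P_\lambda$ | $\mathsf m_0\lesssim\min\{1,(m\lambda)^{-1}\}$, $\ \mathsf m_1\lesssim\lambda^{-1}$ |
| $\delta_m^*\tilde P_\lambda$ | $\mathsf m_0\lesssim\min\{\lambda,m^{-1}\}$, $\ \mathsf m_1\lesssim1$ |
| $Q_\lambda P_\lambda$ | $\mathsf m_j\lesssim\lambda^{-j-}$ |
| $(1-Q_\lambda)P_\lambda(\partial_t-i\omega)^{-1}$ | $\mathsf m_j\lesssim\lambda^{-1-j-}$ |

For $\lambda>\mu_0$ and $m\le m_0$, all kernels below are *short*: they are supported in $|X|\le T^{1-\eta/2}$, up to errors $O(T^{-N})$ for every $N$. Likewise, on the block $\psi$ has time frequency at most $T^{-1+\eta/2}$, up to such errors. We discard these errors.

Short kernels respect the weight $W$. They enlarge the block and the regions $I_\lambda$ only by $O(T^{1-\eta/2})$. This happens a bounded number of times, and we do not record it.

Finally, $\mathcal B$ denotes a short bilinear form
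$$\mathcal B(v_1,v_2)(X)=\int v_1(X-X_1)\,v_2(X-X_2)\,dK(X_1,X_2).$$
Its mass is that of $K$.

## 3. The fixed time estimates

This section collects the properties of $\omega$, disposes of very long waves and very distant particles, and locates $z_\lambda$ in space.

### 3.1. The dispersion relation

**Lemma 3.1.** *On $(0,2\pi)$ we have $\omega''<0$ and*
$$\omega\approx|\xi|\ell^{1/2},\qquad|\omega''|\approx|\xi|^{-1}\ell^{-1/2},\qquad|\omega^{(k)}|\lesssim|\xi|^{1-k}\ell^{1/2}.$$
*If $\xi_1+\xi_2+\xi_3\in2\pi\mathbb Z$ and $0<|\xi_1|\le|\xi_2|\le|\xi_3|$, then*
$$|\omega(\xi_1)\pm\omega(\xi_2)\pm\omega(\xi_3)|\gtrsim\omega(\xi_1)/\ell(\xi_3). \tag{3.1}$$
*For $k\ge2$,*
$$k\omega(\xi)-\omega(k\xi)\gtrsim\omega(\xi)/\ell(\xi). \tag{3.2}$$

*Proof.* The function $s=\omega^2$ satisfies $s''=-4\log(2\sin\frac\xi2)$ and $s(0)=s'(0)=0$. This gives the first and third bounds. We have $\omega''=-H/(4s^{3/2})$, where $H=s'^2-2ss''$. Since $H(0+)=0$ and $H'=4s\cot\frac\xi2$, we get $H\approx\xi^2\ell$ on $(0,\pi]$. The rest of the interval follows by symmetry.

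Now extend $\omega|_{[0,\pi]}$ by a constant beyond $\pi$. For $0<a\le b\le\pi$, concavity gives
$$\omega(a)+\omega(b)-\omega(a+b)\ge\frac a2\Big(\omega'\big(\tfrac a2\big)-\omega'(b)\Big)\gtrsim a\,\frac{\ell(a/2)-\ell(b)}{\ell(a/2)^{1/2}}\gtrsim\frac{\omega(a)}{\ell(b)}.$$
As $|\xi_3|\le|\xi_1|+|\xi_2|$, this proves (3.1) for the signs $(+,-)$. For the other signs the left side is at least $\omega(\xi_1)$. Taking $a=b$ and using subadditivity gives (3.2). ∎

### 3.2. Long waves and distant particles

Let $F^{far}$ be the part of $F$ with $m>m_0$. Let $u^b_\lambda=P_\lambda u-z_\lambda$.

**Lemma 3.2.** *We have*
$$\|WF^{far}\|_2\lesssim\epsilon_1^2T^{-9/4+3\kappa},\qquad T^{1/2}\|u^b_\lambda\|_\infty+\|Wu_\lambda^b\|_2\lesssim\epsilon_1^2T^{-1/2+3\eta}. \tag{3.3}$$
*For $T^{-1}\le\lambda\le T^{-1+3\eta}$ and $|t|\lesssim T$,*
$$\|WP_{\le\lambda}p\|_2+T^{-1}\|WP_{\le\lambda}q\|_2\lesssim\epsilon_2T^{-1/2+C\eta}. \tag{3.4}$$
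*In this frequency range, the first and third bounds in (2.3) hold with $C\epsilon_2$ in place of $\epsilon_1$.*

*Proof.* By (2.2), $\|q\|_\infty^2\le2\|q\|_2\|r\|_2\lesssim\epsilon_1^2\langle t\rangle^{1/2+2\kappa}$. Also $\|W\delta_mv\|_2\lesssim(m^{-1}+T^{-1})\|Wv\|_2$, and likewise for $\delta_m^*$. Therefore
$$\|WF^{far}\|_2\lesssim\sum_{m>m_0}m^{-2}(m^{-1}+T^{-1})^2\|q\|_\infty\|Wq\|_2,$$
which gives the first bound. Next we use the bounds on $r$ for $m\le\langle t\rangle$, and those on $q$ for larger $m$. For all $t$ this gives
$$\sum_{m\ge1}\frac1m\Big(\langle t\rangle^{1/2}\|G(A_mr)\|_\infty+\|W_tG(A_mr)\|_2\Big)\lesssim\epsilon_1^2\langle t\rangle^{-1/2+2\eta}. \tag{3.5}$$
A multiplier with $|n|+T^{-1}|n'|\le1$ is bounded on $\ell^2(W)$. Hence $P_\lambda\delta_m^*$ and $P_{\le\lambda}\delta_m^*$ have norm $O(\lambda)$ there, for all $m$ and all $\lambda\ge T^{-1}$. The first one also has norm $O(\lambda)$ on $\ell^\infty$. Since $u_\lambda^b=(1-Q_\lambda)P_\lambda(\partial_t-i\omega)^{-1}\psi F$, the second bound in (3.3) follows.

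For (3.4) we write
$$p(t)=\cos(t\omega)p(0)-\omega\sin(t\omega)q(0)+\int_0^t\cos((t-t')\omega)\,\psi F\,dt'.$$
On $|\xi|\lesssim\lambda$ these multipliers have norm $O(T^{C\eta})$ on $\ell^2(W)$. The data contribute $\epsilon\lambda^{1/2}$, and by (3.5) the integral contributes $\epsilon_1^2\lambda T^{1/2+2\eta}$. The bound for $q$ follows by integration in time.

Finally, (2.4), (3.4) and (3.5) give $\|Lz_\lambda\|_2\lesssim\epsilon_2T^{1/2+C\eta}$ and $\|E_\lambda\|_2\lesssim\epsilon_1^2\lambda T^{-1/2+2\eta}$. These suffice, because $\kappa+\theta=\frac12+\frac\kappa2$. ∎

### 3.3. The elliptic-hyperbolic decomposition

We split
$$z_\lambda=z^h_\lambda+z^e_\lambda,\qquad z^h_\lambda=\chi_\lambda(\xi_*)z_\lambda,$$
and set $z=\sum z_\lambda$, $z^h=\sum z^h_\lambda$.

**Lemma 3.3.** *For $\lambda>\mu_0$,*
$$\|Wz_\lambda^e\|_2+\lambda^{-1}\|W\nabla z_\lambda^e\|_2+\lambda^{-1/4}\|z_\lambda^e\|_4+\lambda^{-1/2}\|z_\lambda^e\|_\infty\lesssim\lambda^{0-}Y_\lambda/T, \tag{3.6}$$
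$$\omega(D)z_\lambda=\omega(\xi_*)z^h_\lambda+O_W(\lambda^{1-}Y_\lambda/T), \tag{3.7}$$
$$\|\nabla(e^{-i\phi}z^h_\lambda)\|_2\lesssim\epsilon_1\lambda^{1/4-}T^{\kappa-1}. \tag{3.8}$$

*Proof.* In the left quantization,
$$\operatorname{Op}\big((x+t\omega')n\big)v=\operatorname{Op}(n)Lv+i\operatorname{Op}(\partial_\xi n)v.$$
Suppose that $v$ and $n$ are localized at frequency $\lambda$, and that $|\partial_\xi^kn|\lesssim\beta\lambda^{-k-}$. By Schur's test and (2.4), the right side has norm $\lesssim\beta\lambda^{0-}\|Lv\|_2$.

Let $\varphi^\circ=1$ on $J_\lambda$, with support in the interior of $\{\chi_\lambda=1\}$. First take
$$n=\frac{W(1-\chi_\lambda(\xi_*))\varphi^\circ(\xi)}{x+t\omega'(\xi)},\qquad\beta=T^{-1},$$
with $v=z_\lambda$ and with $v=\nabla z_\lambda$. Here $\|L\nabla z_\lambda\|_2\lesssim\lambda^{1-}Y_\lambda$, since $Lz_\lambda$ has space-time frequency $O(\lambda^{1-})$. Also $|\nabla\chi_\lambda(\xi_*)|\lesssim\lambda^{0-}/T$. This proves the two $\ell^2$ bounds in (3.6), and the others follow by Gagliardo–Nirenberg.

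Next, for $a=\omega$ or $a=e^{i\xi}$, take
$$n=\chi_\lambda(\xi_*)\varphi^\circ(\xi)\,\frac{a(\xi)-a(\xi_*)}{t(\omega'(\xi)-\omega'(\xi_*))},\qquad\beta=\lambda/T.$$
We get $\chi_\lambda(\xi_*)(a(D)-a(\xi_*))z_\lambda=O_W(\lambda^{1-}Y_\lambda/T)$. Together with the first part, applied to $v=\omega(D)z_\lambda$, this gives (3.7). It also gives (3.8); for the time derivative we use $\partial_tz_\lambda=i\omega(D)z_\lambda+E_\lambda$ and (2.3). ∎

**Lemma 3.4.** *Let $v$ have frequency in $J_\lambda$, let $\gamma=e^{-it\omega}\hat v$, and let $\Lambda=t\lambda^{-1}\ell(\lambda)^{-1/2}\ge\lambda^{-2}$. Then $\|\gamma\|_\infty\lesssim\lambda^{1/2}\|Lv\|_2$ and*
$$v(x)=\frac{e^{i\phi-i\pi/4}\,\gamma(\xi_*)}{(2\pi t|\omega''(\xi_*)|)^{1/2}}+O\big(\Lambda^{-3/4}\|Lv\|_2\big).$$

*Proof.* We have $\|\gamma'\|_{L^2}\approx\|Lv\|_2$, which gives the first bound. Outside $I_\lambda$ we integrate by parts once.

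Inside $I_\lambda$, write $\gamma=\gamma(\xi_*)\tilde\varphi_\lambda+\gamma_1$, and apply stationary phase to the first term. The second term satisfies $|\gamma_1|\lesssim|\xi-\xi_*|^{1/2}\|Lv\|_2$. We bound it directly where $|\xi-\xi_*|\le\Lambda^{-1/2}$, and integrate by parts once elsewhere. ∎

## 4. The normal form expansion

Our goal here is to express the force in terms of $z$. Let $\mathcal R_\lambda=\delta_1\tilde P_\lambda/(2i\omega(D))$, a kernel of mass $O(1)$. Then
$$r=f+r_{lo}+\mathcal G(\psi F),\qquad f=\sum f_\lambda,\quad f_\lambda=2\operatorname{Re}\mathcal R_\lambda z_\lambda,\quad r_{lo}=P_{\le\mu_0}r. \tag{4.1}$$
Here $\mathcal G=\sum\mathcal G_\mu$ is the real convolution operator with
$$\mathcal G_\mu F=2\operatorname{Re}\mathcal R_\mu(1-Q_\mu)P_\mu(\partial_t-i\omega)^{-1}F .$$
We split $f=f^h+f^e$, where
$$f^+=\sum\mathcal R_\lambda z^h_\lambda,\qquad f^h=2\operatorname{Re}f^+,\qquad f^e=\sum f^e_\lambda,\quad f^e_\lambda=2\operatorname{Re}\mathcal R_\lambda z_\lambda^e.$$

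Slowly varying amplitudes are measured by
$$|g|_*=\|g\|_\infty+T^{-1/2}\|Wg\|_2+T^{1/2-\kappa}\|W\nabla g\|_2.$$
For $s\in\{\frac15,\frac1{10}\}$, an element of $\mathcal H^s$ is a function together with a representation
$$\Phi=g_0+\sum_{0<|k|\le10}\sum_\nu e^{ik\phi}g_{k,\nu},\qquad\operatorname{supp}g_{k,\nu}\subset I_\nu.$$
Its norm is $\|\Phi\|_{\mathcal H^s}=|g_0|_*+\sup\nu^{-s}|g_{k,\nu}|_*$. We call $g_0$ its *mean part*, and write $g_1=\sum_\nu g_{1,\nu}$.

The norm $|\cdot|_*$ is an algebra norm, and the regions $I_\nu$ have bounded overlap. Hence
$$\|\Phi_1\Phi_2\|_{\mathcal H^s}\lesssim\|\Phi_1\|_{\mathcal H^s}\|\Phi_2\|_{\mathcal H^s}.$$
No harmonic with $|k|>10$ will arise. Multiplication by $\psi$ is also bounded on $\mathcal H^s$.

The section has two results. The first says that the normal form keeps only the harmonic $k=1$.

**Proposition 4.1.** *For $\lambda>\mu_0$ and $\Phi\in\mathcal H^s$,*
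$$Q_\lambda P_\lambda\Phi=\varphi_\lambda(\xi_*)e^{i\phi}g_1+O_W\big(\lambda^{-1-}T^{\kappa-1/2}\|\Phi\|_{\mathcal H^s}\big), \tag{4.2}$$
$$\|LQ_\lambda P_\lambda\delta_m^*\Phi\|_2\lesssim\lambda^{0-}T^{1/2+\kappa}\|\Phi\|_{\mathcal H^s}. \tag{4.3}$$

The second places the force in this algebra.

**Proposition 4.2.** *There is a real function $b_0$ so that, for $m\le m_0$,*
$$G(A_mr)=3(A_mf)^2+6\,A_mb_0\,A_mf+G_m, \tag{4.4}$$
*and the following bounds hold.*

*a) The free part satisfies*
$$\|A_mf^+\|_{\mathcal H^{1/5}}+|A_mf^e|_*\lesssim m^{-\kappa}\epsilon_1T^{-1/2},$$
$$\|Wf^e\|_2\lesssim\epsilon_1T^{-1/2+\kappa/2},\qquad\sum\mu^{0-}\|f_\mu^e\|_4\lesssim\epsilon_1T^{-3/4+\kappa/2-\eta/5}.$$

*b) The mean strain satisfies*
$$|b_0|_*\lesssim\epsilon_1T^{-1+C\eta},\qquad\|W\nabla(\psi b_0)\|_{L^2_t\ell^2_x}\lesssim\epsilon_1T^{\kappa-1}.$$

*c) The remaining terms satisfy $\sum m^{-1}\|G_m\|_{\mathcal H^{1/10}}\lesssim\epsilon_1^2T^{-3/2}$. Moreover,*
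$$G_m=-4(A_mf^h)^3+6\,A_mf^h\,A_m\rho+O_W(\epsilon_1^2T^{-3/2+2\kappa/3}),\qquad\rho=6\sum_m\frac1m\,\mathcal G\delta_m^*\,\psi\operatorname{Re}(A_mf^+)^2.$$

### 4.1. Convolutions of modulated waves

**Lemma 4.3.** *Let $K$ be a short kernel, let $g$ be supported in $I_\nu$, and let $0<|k|\le10$. Then $K*(e^{ik\phi}g)=e^{ik\phi}\tilde g$, where*
$$|\tilde g|_*\lesssim(\mathsf m_0+\mathsf m_1\nu^{1-}T^{-\kappa})|g|_*, \tag{4.5}$$
$$\|W(\tilde g-\hat K(k\,d\phi)g)\|_2\lesssim\Big(\mathsf m_1T^{\kappa-1/2}+\min\{\mathsf m_2\nu^{1-}T^{-1/2},\ \mathsf m_1\nu^{1/2-}\}\Big)|g|_*. \tag{4.6}$$

*Proof.* We have
$$\tilde g(X)=\int e^{ik(\phi(X-X')-\phi(X))}g(X-X')\,dK(X').$$
Let $\Xi=\nu^{1-}/T$. The exponential has gradient $O(\Xi|X'|)$ in $X$. It differs from $e^{-ikX'\cdot d\phi}$ by $O(\min\{\Xi|X'|^2,\Xi^{1/2}|X'|\})$. Finally, $\|W(g(\cdot-X')-g)\|_2\lesssim|X'|\,\|W\nabla g\|_2$. Both bounds follow. ∎

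Let $S_\nu=\chi_0(D_t/(c\,\omega(\nu)))$, with $c$ a small absolute constant. Its symbol vanishes at $k\,d\phi$ in $I_\nu$, so (4.6) gives
$$\|WS_\nu(e^{ik\phi}g)\|_2\lesssim\nu^{-1-}T^{\kappa-1/2}|g|_*. \tag{4.7}$$

**Lemma 4.4.** *Let $\mathcal G_{mm'}=A_m\mathcal G\delta_{m'}^*$, with $m,m'\le m_0$. Then*
$$\|\mathcal G_{mm'}\Phi\|_{\mathcal H^{1/5}}\lesssim T^{0+}\|\Phi\|_{\mathcal H^{1/5}}.$$
*If $\Phi$ has no mean part, then also $\|\mathcal G_{mm'}\Phi\|_{\mathcal H^{1/10}}\lesssim\|\Phi\|_{\mathcal H^{1/5}}$.*

*Proof.* The piece $K_\mu=A_m\mathcal G_\mu\delta_{m'}^*$ has $\mathsf m_0\lesssim\mu^{0-}$ and $\mathsf m_1\lesssim\mu^{-1-}$. Applying $\nabla$ multiplies both bounds by $\mu^{1-}$. This settles the mean part.

Consider now $\Phi=e^{ik\phi}g$, with $g$ supported in $I_\nu$. We write
$$\mathcal G_{mm'}=K+\sum_{\mu<\nu}K_\mu S_\nu,\qquad K=\sum_{\mu\ge\nu}K_\mu+\sum_{\mu<\nu}K_\mu(1-S_\nu).$$
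We have $1-S_\nu=\partial_tS'$, where $S'$ has $\mathsf m_j\lesssim\nu^{-1-j-}$. Hence $K$ has
$$\mathsf m_0\lesssim\nu^{0-},\qquad\mathsf m_1\lesssim\nu^{-1}T^{0+}. \tag{4.8}$$
By (4.5), $K*\Phi$ is a harmonic whose amplitude has norm $\lesssim\nu^{0-}|g|_*$.

We put $g_0=\sum_{\mu<\nu}K_\mu S_\nu\Phi$ in the mean part. It is supported near $I_\nu$. By (4.7) and Bernstein's inequality,
$$\nu T^{0-}\|Wg_0\|_2+\nu^{1/2}\|g_0\|_\infty+\|W\nabla g_0\|_2\lesssim\nu^{0-}T^{\kappa-1/2}|g|_*, \tag{4.9}$$
where $T^{0-}=1/T^{0+}$. Since $\nu\ge T^{-1}$, this gives $|g_0|_*\lesssim\nu^{-2\kappa-}|g|_*$. The weight $\nu^{1/5}$ allows us to sum over $\nu$. ∎

*Proof of Proposition 4.1.* We prove (4.2) together with
$$\|LQ_\lambda P_\lambda\Phi\|_2\lesssim\lambda^{-1-}T^{1/2+\kappa}\|\Phi\|_{\mathcal H^s}.$$
This implies (4.3) by (2.4), since $[L,\delta_m^*]$ is a translation.

For the mean part, write $Q_\lambda P_\lambda=K\delta_1$ with $K$ of mass $\lambda^{-1-}$. For a harmonic with $\nu>C_0\lambda$ we have $Q_\lambda P_\lambda=Q_\lambda P_\lambda S_\nu$, and we use (4.7).

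For $\nu\le C_0\lambda$ we apply (4.6), with the second moment, to $Q_\lambda P_\lambda$ and to $\omega'(D)Q_\lambda P_\lambda$. The symbol of $Q_\lambda P_\lambda$ at $k\,d\phi$ vanishes for $k<0$. It also vanishes for $k\ge2$, by (3.2) and the choice of $c_0$. For $k=1$ it equals $\varphi_\lambda(\xi_*)$, and the symbol of $LQ_\lambda P_\lambda$ carries the extra factor $x+t\omega'(\xi_*)=0$. The errors are summable in $\nu$ because of the weight $\nu^s$. ∎

### 4.2. Proof of Proposition 4.2

*Step 1: The free part.* By (2.3) and Lemma 3.3,
$$|e^{-i\phi}z_\nu^h|_*+|z^e_\nu|_*\lesssim\epsilon_1\nu^{1/4-}T^{-1/2}.$$
In particular $\|z\|_{\mathcal H^{1/5}}\lesssim\epsilon_1T^{-1/2}$. By (4.5), applying $A_m\mathcal R_\nu$ multiplies these bounds by
$$\min\{1,(m\nu)^{-1}\}+\nu^{0-}T^{-\kappa}\lesssim m^{-\kappa}\nu^{-\kappa-}.$$
This gives the first bound in a). The other two follow by summing (3.6), where the arcs of size $\mu_0$ dominate.

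*Step 2: The small terms.* Bernstein's inequality and Lemma 3.2 give
$$|r_{lo}|_*\lesssim\epsilon_2T^{-1+C\eta},\qquad\|W\nabla r_{lo}\|_2\lesssim\epsilon_2T^{-3/2+C\eta},\qquad|\mathcal G(\psi F^{far})|_*\lesssim\epsilon_1^2T^{-3/2}.$$

*Step 3: Iteration.* By (4.1),
$$A_mr=A_m\big(f+r_{lo}+\mathcal G(\psi F^{far})\big)+\sum_{m'}\frac1{m'}\mathcal G_{mm'}\,\psi G(A_{m'}r).$$
We expand $G$ by Taylor's formula and substitute this identity repeatedly. Then $G(A_mr)$ becomes a finite sum of multilinear expressions of degree less than ten in $f$, $r_{lo}$ and $\mathcal G(\psi F^{far})$, plus terms with at least ten factors.

Each factor is $O(\epsilon_1T^{-1/2})$ in $\ell^\infty$ and $O(\epsilon_1T^\eta)$ in $\ell^2(W)$, and its gradient is $O(\epsilon_1)$ in $\ell^\infty$. So the terms with ten factors are mean parts with $|\cdot|_*\lesssim\epsilon_1^2T^{-3}$.

The other terms are estimated in $\mathcal H^{1/5}$ by the product rule and Lemma 4.4, each sum over $m'$ costing $\log T$. Up to an error of norm $\epsilon_1^2T^{-2+C\eta}$, we obtain
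$$G(A_mr)=3(A_mf)^2-4(A_mf)^3+6\,A_mf\,A_m(r_{lo}+\rho_2),\qquad\rho_2=3\sum\frac1{m'}\mathcal G\delta_{m'}^*\,\psi(A_{m'}f)^2.$$

*Step 4: The mean strain.* Define
$$b_0=r_{lo}+\sum\frac1{m'}\mathcal G\delta_{m'}^*\,\psi\big[6|A_{m'}f^+|^2+3(A_{m'}f^e)^2\big].$$
The bracket is a mean part of norm $\lesssim m'^{-2\kappa}\epsilon_1^2T^{-1}$. This gives the first bound in b).

For the second we cannot afford a logarithm, so we use Plancherel's theorem in space-time. On $J_\mu$ the symbol of $\mathcal G\delta_1^*$ is
$$O\big(\mu^2/(\omega(\mu)M_\mu)\big)=O(1),$$
and its $\xi$ derivative is $O(T)$. So this operator is bounded on $L^2_t\ell^2_x(W)$. It commutes with $\nabla$, and b) follows.

The rest of $r_{lo}+\rho_2$ is
$$\rho'=\rho+6\sum\frac1{m'}\mathcal G\delta_{m'}^*\,\psi\,A_{m'}f^hA_{m'}f^e.$$
Here $\mathcal G$ acts on functions with no mean part. Lemma 4.4 therefore gives $\|A_m\rho'\|_{\mathcal H^{1/10}}\lesssim\epsilon_1^2T^{-1}$. With the factor $m^{-\kappa}$ from a), this proves the first claim in c).

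For the second claim, note that $\|W\Phi\|_2\lesssim T^{1/2}\|\Phi\|_{\mathcal H^s}$. Also, every cubic term containing $f^e$ is $O_W(\epsilon_1^2T^{-1+}\|Wf^e\|_2)$. ∎

## 5. The asymptotic equation

We now identify the leading part of $E_\lambda$. Set $B=\psi(f^e+b_0)$.

**Proposition 5.1.** *There is a real function*
$$\Theta=-\tfrac32\,\omega(\xi_*)B+\Gamma(t,\xi_*)|z^h|^2,$$
*with $|\Gamma|+\lambda|\partial_\xi\Gamma|\lesssim\lambda T^{0+}$ on $I_\lambda$, such that for $\lambda\ge C_0\mu_0$*
$$E_\lambda=i\Theta z_\lambda^h+O_W(\lambda^{0-}\epsilon_1^2T^{\kappa-3/2}). \tag{5.1}$$

By Proposition 4.2 and (3.8), in the region $I_\lambda$ we then have
$$T^{1/2}\|\Theta\|_\infty+T^{1/2-\kappa}\|\Theta\|_2+T^{3/4-\kappa/2+\eta/5}\|\Theta\|_4+T^{1-\kappa}\|\delta_1\Theta\|_2\lesssim\epsilon_1\lambda^{1-}. \tag{5.2}$$
In particular (5.1) gives $\|E_\lambda\|_2\lesssim\epsilon_1^2\lambda^{1/4}T^{\kappa-1}$. Together with Lemma 3.2, this improves the third bound in (2.3).

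### 5.1. Freezing one quadratic factor

Let $F_2(b,v)=3\sum m^{-1}\delta_m^*(A_mb\,A_mv)$.

**Lemma 5.2.** *Let $\lambda\ge C_0\mu_0$.*

*a) For $K=Q_\lambda P_\lambda$ or $K=\omega'(D)Q_\lambda P_\lambda$,*
$$KF_2(b,v)=b\,KF_2(1,v)+\sum m^{-1}\mathcal B_m(\nabla b,A_mv),$$
*where the forms $\mathcal B_m$ have mass $\lambda^{0-}$.*

*b) We have $Q_\lambda P_\lambda z=z_\lambda+O_W(\lambda^{-1-}\epsilon_1T^{\kappa-1})$. Further,*
$$2Q_\lambda P_\lambda F_2(1,f)=-\tfrac{3i}2\omega(D)z_\lambda+\mathfrak r_\lambda,\qquad\|W\mathfrak r_\lambda\|_2+T^{-1/2}\|L\mathfrak r_\lambda\|_2\lesssim\lambda^{0-}\epsilon_1T^{\kappa-1}.$$

*Proof.* a) The kernel of $K\delta_m^*$ satisfies $\mathsf m_1+m\,\mathsf m_0\lesssim\lambda^{0-}$. The difference $A_mb(X-X')-b(X)$ is a superposition of translates of $\nabla b$, of mass $O(|X'|+m)$.

b) By (4.3), Proposition 4.2 and (3.3),
$$\|LE_\lambda\|_2\lesssim\lambda^{0-}\epsilon_1^2T^{\kappa-1/2}.$$
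Summing over the arcs which meet $J_\lambda$, we have
$$Q_\lambda P_\lambda z-z_\lambda=-\sum_{\lambda'}(1-Q_{\lambda'})P_{\lambda'}(\partial_t-i\omega)^{-1}E_\lambda.$$
This function has norm $\lesssim\lambda^{-1-}\|E_\lambda\|_2$, and its image under $L$ has norm $\lesssim\lambda^{-1-}\|LE_\lambda\|_2$. By (2.3) and (2.4), the first claim follows.

Since $Q_\lambda P_\lambda\bar z=0$, we have
$$2Q_\lambda P_\lambda F_2(1,f)=-\frac{3i}2\,\frac{\omega_0^2}{\omega}(D)\,Q_\lambda P_\lambda z,$$
where $\omega_0^2$ is the series for $\omega^2$ truncated at $m_0$. The symbol $\omega^2-\omega_0^2$ is $O(m_0^{-2})$, with derivative $O(m_0^{-1})$. It contributes $m_0^{-2}Y_\lambda$ to $\|\mathfrak r_\lambda\|_2$ and $m_0^{-1}Y_\lambda$ to $\|L\mathfrak r_\lambda\|_2$. Both are acceptable, as $Y_\lambda\le\epsilon_1T^{1/2+\kappa/2}$. The difference $Q_\lambda P_\lambda z-z_\lambda$ was estimated above. ∎

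### 5.2. Proof of Proposition 5.1

The contribution of $F^{far}$ is an error by (3.3). By (4.4),
$$\psi G(A_mr)=6\,A_mB\,A_mf+3\psi\big[(A_mf^h)^2-(A_mf^e)^2\big]+\psi G_m.$$

**A. The quadratic terms.** The bracket has no harmonic $k=1$, and its norm is $\lesssim m^{-2\kappa}\epsilon_1^2T^{-1}$. By (4.2) it contributes an error, since $\delta_m^*$ gains a factor $\lambda$.

The first term contributes $2Q_\lambda P_\lambda F_2(B,f)$. We have
$$\|B\|_\infty\lesssim\epsilon_1T^{-1/2},\qquad\|W\nabla B\|_2\lesssim\epsilon_1T^{\kappa-1},\qquad\|A_mf\|_\infty\lesssim m^{-\kappa}\epsilon_1T^{-1/2}.$$
So Lemma 5.2 and (3.7) show that it equals $-\frac{3i}2\omega(\xi_*)Bz^h_\lambda$, up to an error.

**B. The cubic terms.** By Proposition 4.2 c), we may replace $\psi G_m$ by
$$\Phi_m=\psi\big[-4(A_mf^h)^3+6\,A_mf^hA_m\rho\big],\qquad\|\Phi_m\|_{\mathcal H^{1/5}}\lesssim\epsilon_1^3T^{-3/2+}.$$
By (4.2), we only need its harmonic $k=1$ in $I_\lambda$.

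There we replace each kernel by its symbol. By (4.6), now using only first moments, and by (4.8) and (4.9), each replacement inside $\Phi_m$ costs $O_W(\lambda^{-1}\epsilon_1^3T^{-3/2+})$. The outer operator $\delta_m^*$ gains a factor $\lambda$, and replacing it by its symbol costs $O_W(\epsilon_1^3T^{-3/2+})$. After summation in $m$ all these are errors.

It remains to compute the symbols. Write
$$\xi=\xi_*,\qquad d_m(\xi)=\frac{e^{im\xi}-1}m,\qquad \mathsf q=\frac{z^h}{2i\omega(\xi)},\qquad\varphi_>=\sum\varphi_\mu.$$
Then $A_mf^+$ is replaced by $d_m(\xi)\mathsf q$. The harmonic $k=2$ of $A_m\rho$ is replaced by
$$\frac{\psi\,\varphi_>(2\xi)\,d_m(2\xi)\,\mathsf c}{\omega(2\xi)^2-4\omega(\xi)^2}\,\mathsf q^2,\qquad\mathsf c=3\sum\frac1m\overline{d_m(2\xi)}\,d_m(\xi)^2.$$
We multiply the harmonic $k=1$ of $\Phi_m$ by $m^{-1}\overline{d_m(\xi)}\,\varphi_\lambda(\xi)$ and sum over $m$. The result is $i\Gamma|z^h|^2\varphi_\lambda(\xi_*)z^h$, where
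$$\Gamma=\frac{\psi}{8\omega(\xi)^3}\Big[12\sum\frac{|d_m(\xi)|^4}m+\frac{2\psi\,\varphi_>(2\xi)\,|\mathsf c|^2}{4\omega(\xi)^2-\omega(2\xi)^2}\Big].$$
This is real. Its bounds follow from (3.2) and from $|d_m(\xi)|\le|\xi|$, $|d_m'|\le1$. In particular the factor $|\mathsf c|\lesssim|2\xi|\lambda^2T^{0+}$ absorbs the derivative of the cutoff.

Finally, (4.2) applied to $z$, Lemma 5.2 b) and (3.6) give
$$\varphi_\lambda(\xi_*)z^h=z^h_\lambda+O_W(\lambda^{-1-}\epsilon_1T^{\kappa-1}).$$
This proves (5.1). ∎

## 6. The energy estimates

The aim of this section is the following bound for $w=Lz_\lambda$.

**Proposition 6.1.** *If $\lambda\ge T^{-1+2\eta}$ and $t\in[T,2T]$, then*
$$\|w(t)\|_2\le\|w(T)\|_2+C\epsilon_1Y_\lambda.$$

We sum this over dyadic $T$, starting either from Lemma 3.2 or from a bounded time. As $Y_\lambda$ grows geometrically with $T$, we obtain
$$\|Lz_\lambda\|_2\lesssim\epsilon_2\langle t\rangle^\kappa\lambda^{-\theta}, \tag{6.1}$$
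which improves the first bound in (2.3).

*Proof.* The equation for $w$ is
$$(\partial_t-i\omega)w=LQ_\lambda P_\lambda(\psi F).$$
We call a term *acceptable* if its norm in $L^1_t\ell^2_x$ is $O(\epsilon_1Y_\lambda)$. This holds if its $\ell^2$ norm is $O(\lambda^{0-}\epsilon_1^2T^{\kappa-1})$.

By (3.3), (4.3) and Proposition 4.2 c), the terms $F^{far}$ and $G_m$ are acceptable. We are left with $\psi F_2(f,f)+2F_2(\psi b_0,f)$. We split the first term according to the smaller of its two input frequencies.

**Step 1: Balanced interactions.** Suppose the smaller input frequency lies between $\lambda/C_0$ and $C_0\lambda$. Then all three frequencies are comparable. Since $c_0$ is small, (3.1) shows that $Q_\lambda P_\lambda$ annihilates these terms.

**Step 2: High-high interactions.** Suppose both inputs have frequency at least $C_0\lambda$. Products $zz$ and $\bar z\bar z$ have time frequency much larger than $\omega(\lambda)$, and are annihilated. There remain the products $z_\nu\bar z_{\nu'}$, with neighbouring arcs $\nu,\nu'$. Set
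$$\Pi_y=z_\nu(x)\bar z_{\nu'}(x-y),\qquad\Pi_y'=E_\nu(x)\bar z_{\nu'}(x-y)+z_\nu(x)\bar E_{\nu'}(x-y).$$

Let $(\sigma,\xi)$ be the output frequency, and let $\xi_2$ be the frequency of $z_{\nu'}$. Passing from $\psi\Pi_y$ to $\psi\Pi'_y+\psi'\Pi_y$ multiplies the symbol by $i\Omega$, where
$$\Omega=\sigma-\omega(\xi+\xi_2)+\omega(\xi_2).$$
On the support of $Q_\lambda P_\lambda$, (3.1) gives $|\Omega|\gtrsim\omega(\lambda)/\ell(\nu)$. Up to powers of $\ell(\lambda)$, the symbol $1/\Omega$ is smooth on the scale $\lambda$ in $(\sigma,\xi)$, and on the scale $\nu$ in $\xi_2$.

We divide by $\Omega$, use the factor $\lambda$ from $\delta_m^*$, and sum over $m$. The interaction becomes
$$\sum_yK_y*(\psi\Pi_y'+\psi'\Pi_y),\qquad\sum_y(1+\nu|y|)\,\mathsf m_0(K_y)\lesssim\lambda^{0-}.$$
Here the $K_y$ are short kernels at spatial frequency $\lambda$. By (2.4), applying $L$ costs $\lambda^{0-}TW$.

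Now insert (5.1) in $\Pi_y'$. Because $\Theta$ is real, the main term is
$$i\big(\Theta(x)-\Theta(x-y)\big)z^h_\nu(x)\bar z^h_{\nu'}(x-y).$$
Every other term contains either the error in (5.1), or the product of $\Theta z^h$ with an elliptic factor. By (5.2) and (3.6),
$$\|W\Pi_y'\|_2\lesssim(1+\nu|y|)\,\nu^{1/4-}\epsilon_1^3T^{\kappa-2}.$$
This is acceptable after summation in $\nu$.

For the term with $\psi'=O(T^{-1})$, Lemma 3.3 gives
$$\|W\Pi_y\|_2+T^{1-\kappa}\|W\delta_1\Pi_y\|_2\lesssim(1+\nu|y|)\,\nu^{1/4-}\epsilon_1^2T^{-1/2}.$$
Its contribution is therefore at most
$$\lambda^{0-}\epsilon_1^2T^{-1/2}\min\{1,T^{\kappa-1}/\lambda\}\le\lambda^{0-}\epsilon_1^2T^{-1/2}(T^{\kappa-1}/\lambda)^\theta=\lambda^{-\theta-}\epsilon_1^2T^{\kappa-1-\kappa^2/2}.$$
This is acceptable as well.

**Step 3: Low-high interactions.** Let $b=\psi\sum_{\mu\le\lambda/C_0}f_\mu$ and $\mathbf b=b+\psi b_0$. The remaining terms are $2F_2(b,v)+2F_2(\psi b_0,f)$, where
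$$v=\sum\mathcal R_{\lambda'}z_{\lambda'}$$
is a sum over arcs next to $J_\lambda$. The conjugate terms have negative time frequency, and are annihilated.

For $\mu\le\lambda/C_0$ the regions $I_\mu$ and $I_{\lambda'}$ are separated, so one of the two factors is elliptic. By (3.6), for any $\mathcal B$ of mass one,
$$\|W\mathcal B(f_\mu,z_{\lambda'})\|_2\lesssim\mu^{0-}T^{-1}(a_\mu Y_\lambda+a_\lambda Y_\mu). \tag{6.2}$$
The same holds with $\psi f_\mu$ in place of $f_\mu$. Note also that
$$\sum\mu^{0-}a_\mu\lesssim\epsilon_1T^{-1/2},\qquad a_\lambda\sum\mu^{0-}Y_\mu\lesssim\epsilon_1^2T^{\kappa/2}. \tag{6.3}$$

We apply Lemma 5.2 a) to both parts of $L=x+t\omega'(D)$. For $\psi b_0$ the commutator term is acceptable, by the second bound in Proposition 4.2 b). By Lemma 5.2 b), the main term is
$$\mathbf b\,L\Big(-\frac{3i}2\omega(D)z_\lambda+\mathfrak r_\lambda\Big)=-\frac{3i}2\,\mathbf b\,\omega(D)w+\frac32\,\mathbf b\,\omega'(D)z_\lambda+\mathbf b\,L\mathfrak r_\lambda.$$
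The last two terms are acceptable, by (6.2), (6.3) and the bounds for $b_0$ and $\mathfrak r_\lambda$.

In the first term we replace the operator by the skew-adjoint operator
$$\mathcal A=-\frac{3i}4\big(\mathbf b\,\omega_\lambda+\omega_\lambda\mathbf b\big),\qquad\omega_\lambda=\omega(D)\tilde P_\lambda.$$
The difference is a multiple of $[\mathbf b,\omega_\lambda]w=\mathcal B(\delta_1\mathbf b,w)$, with $\mathcal B$ of mass $\lambda^{0-}$. Its $b_0$ part is acceptable, since $\|\delta_1b_0\|_\infty\le\|\delta_1b_0\|_2\lesssim\epsilon_1T^{-3/2+2\kappa}$. In its $b$ part we write $w=xz_\lambda+t\omega'(D)z_\lambda$.

We have shown that, modulo acceptable terms,
$$(\partial_t-i\omega-\mathcal A)w=\mathcal S:=\sum_{\mu\le\lambda/C_0}\ \sum_{\lambda'}\ \sum_{\varpi\in\{x,t,T\}}\varpi\,\mathcal B\big(\nabla(\psi f_\mu),z_{\lambda'}\big), \tag{6.4}$$
with forms $\mathcal B$ of mass $\lambda^{0-}$.

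**Step 4: The correction.** Suppose that $v_1$ has the space-time frequency support of $\psi f_\mu$, and that $v_2$ has frequency in $J_{\lambda'}$. By (3.1), the function
$$\Omega=\sigma_1+\omega(\xi_2)-\omega(\xi_1+\xi_2)$$
satisfies $|\Omega|\gtrsim\omega(\mu)/\ell(\lambda)$ on these supports. Up to powers of $\ell(\mu)$, it is smooth on the scale $\mu$ in $(\sigma_1,\xi_1)$, and on the scale $\lambda$ in $\xi_2$. So the symbol $1/(i\Omega)$ defines a short bilinear form $\mathcal N$ of mass $\mu^{-1-}$, and
$$v_1v_2=(\partial_t-i\omega)\mathcal N(v_1,v_2)-\mathcal N\big(v_1,(\partial_t-i\omega)v_2\big). \tag{6.5}$$

We apply this in (6.4), where $\nabla$ gains a factor $\mu^{1-}$. We obtain $\mathcal S=(\partial_t-i\omega)\mathcal C+\mathcal S'$, with
$$\mathcal C=\sum\varpi\,\mathcal B_\mu(\psi f_\mu,z_{\lambda'}),\qquad\mathcal S'=\sum\Big[\varpi\,\mathcal B_\mu(\psi f_\mu,E_{\lambda'})+\mathcal B_\mu(\psi f_\mu,z_{\lambda'})\Big].$$
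The various forms $\mathcal B_\mu$ have mass $\mu^{0-}$. By (6.2) and (6.3), $\|\mathcal C\|_2\lesssim\epsilon_1Y_\lambda$, and the second part of $\mathcal S'$ is acceptable.

In the first part of $\mathcal S'$ we use (5.1). The error term gives $\lesssim\sum\mu^{0-}a_\mu\epsilon_1^2T^{\kappa-1/2}$, which is acceptable. Near the support of $\Theta z^h_{\lambda'}$ we have $f_\mu=f_\mu^e$. So by Proposition 4.2 a) and (5.2), the main term is bounded by
$$T\sum\mu^{0-}\|f_\mu^e\|_4\,\|\Theta\|_4\,a_\lambda\lesssim\epsilon_1^3T^{\kappa-1-2\eta/5}. \tag{6.6}$$

It remains to check that $\mathcal A\mathcal C$ is acceptable. Split $\mathcal C=\mathcal C^h+\mathcal C^e$, according to the splitting of $z_{\lambda'}$. Then $\|\mathcal C^e\|_2\lesssim\epsilon_1T^{-1/2}Y_\lambda$, which suffices since $\|\mathbf b\|_\infty\lesssim\epsilon_1T^{-1/2}$.

Near the support of $\mathcal C^h$, every $f_\mu$ in $b$ and in $\mathcal C^h$ is elliptic. Hence
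$$\|\mathcal A\mathcal C^h\|_2\lesssim\Big(\sum\|f_\mu^e\|_4+\|b_0\|_4\Big)\,T\,a_\lambda\sum\mu^{0-}\|f^e_\mu\|_4,$$
which obeys the bound (6.6).

Thus $(\partial_t-i\omega-\mathcal A)(w-\mathcal C)$ is acceptable. Since $i\omega+\mathcal A$ is skew-adjoint and $\|\mathcal C\|_2\lesssim\epsilon_1Y_\lambda$, the proposition follows. ∎

## 7. Wave packets and the long time bounds

It remains to remove the loss $T^\kappa$ from the pointwise bounds. This is only an issue for $\lambda\ge T^{-4\kappa}$, where all powers of $\lambda$ can be absorbed in $T^{C\kappa}$. Let $\gamma_\lambda(t,\xi)=e^{-it\omega(\xi)}\hat z_\lambda(t,\xi)$.

**Proposition 7.1.** *Let $\lambda\ge T^{-4\kappa}$, $\xi\in J_\lambda$ and $t\in[T,2T]$. There is a real phase $\vartheta(t,\xi)$, independent of $\lambda$, so that*
$$|\gamma_\lambda(t,\xi)-e^{i\vartheta}\gamma_\lambda(T,\xi)|\lesssim\epsilon_2T^{-1/20}.$$

### 7.1. Proof of Proposition 7.1

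Let $\chi_1$ be a real bump function with integral one. Define a linear wave $\mathbf u$ and a testing function $\gamma$ by
$$\hat{\mathbf u}(t,\zeta)=2\pi T^{1/2}\chi_1\big(T^{1/2}(\zeta-\xi)\big)e^{it\omega(\zeta)},\qquad\gamma(t)=\sum_xz_\lambda\bar{\mathbf u}.$$
Let $x_\xi(t)$ be the nearest integer to $-t\omega'(\xi)$. Then
$$\|\mathbf u\|_2\lesssim T^{1/4},\qquad\|\langle x-x_\xi\rangle\mathbf u\|_2\lesssim T^{3/4+C\kappa}.$$
The function $\gamma$ is an average of $\gamma_\lambda$ on the scale $T^{-1/2}$. So (6.1) gives $|\gamma-\gamma_\lambda(t,\xi)|\lesssim\epsilon_2T^{-1/4+C\kappa}$. Also $\dot\gamma=\sum_xE_\lambda\bar{\mathbf u}$.

The potential $\Theta$ is too rough to be frozen on the packet, so we first remove its oscillating part. Put
$$\Theta_1=\Theta+\tfrac32\omega(\xi_*)\,\psi\sum_{\mu>T^{-2/3}}f_\mu^e.$$
By (3.6), Proposition 4.2 b) and Proposition 5.1, in $I_\lambda$ we have
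$$\|\Theta_1\|_\infty\lesssim\epsilon_1T^{-1+C\kappa},\qquad\|\delta_1\Theta_1\|_2\lesssim\epsilon_1T^{-4/3+C\kappa}. \tag{7.1}$$
By (5.1), (3.6) and (3.7),
$$E_\lambda=i\Theta_1z^h_\lambda-\frac{3i}2\sum_{T^{-2/3}<\mu\le\lambda/C_0}\psi f_\mu\,\omega(D)z_\lambda+O_W(\epsilon_1^2T^{-3/2+C\kappa}).$$

We apply (6.5) to the sum. By (6.2), and by the estimate of $\mathcal S'$ in Section 6,
$$\|\mathcal N(\psi f_\mu,\omega z_\lambda)\|_2\lesssim\epsilon_1^2\mu^{-3/2}T^{-3/2+C\kappa},\qquad\|\mathcal N(\psi f_\mu,\omega E_\lambda)\|_2\lesssim\epsilon_1^2\mu^{-1}T^{-2+C\kappa}.$$
After testing with $\mathbf u$, the first terms correct $\gamma$ to a function $\tilde\gamma=\gamma+O(\epsilon_1^2T^{-1/4+C\kappa})$. The second terms contribute $O(\epsilon_1^2T^{-13/12+C\kappa})$ to its derivative.

Next we freeze $\Theta_1$ at $x_\xi$. By (7.1), this costs
$$\|\delta_1\Theta_1\|_2\,\|z_\lambda\|_\infty\sum_{x\in I_\lambda}|x-x_\xi|^{1/2}|\mathbf u|\lesssim\epsilon_1^2T^{-13/12+C\kappa}.$$
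Replacing $z^h_\lambda$ by $z_\lambda$, and $\gamma$ by $\tilde\gamma$, in the frozen term costs less. Thus
$$\frac{d}{dt}\tilde\gamma=i\Theta_1(t,x_\xi)\,\tilde\gamma+O(\epsilon_1^2T^{-13/12+C\kappa}).$$
For $\kappa$ small, the proposition follows with $\vartheta=\int_T^t\Theta_1(t',x_\xi(t'))\,dt'$. ∎

### 7.2. Proof of Proposition 2.1

By Lemma 3.4 and (6.1), $|\gamma_\lambda|\lesssim\epsilon_2\langle t\rangle^\kappa\lambda^{\kappa/2}$. We use this up to the time $\lambda^{-1/(4\kappa)}$, and Proposition 7.1 afterwards. This gives
$$|\gamma_\lambda|\lesssim\epsilon_2\lambda^{-1/4+\kappa/2}. \tag{7.2}$$
Lemma 3.4 now yields $\|z_\lambda\|_\infty\lesssim\epsilon_2T^{-1/2}\lambda^{1/4}$. So all three bounds in (2.3) are improved.

For (2.2) we write
$$u=z+\sum u^b_\lambda+P_{\le\mu_0}u.$$
By Lemma 3.2 and Bernstein's inequality,
$$T^{1/2}\|u-z\|_\infty+\|u-z\|_2\lesssim\epsilon_2T^{-1/2+C\eta}. \tag{7.3}$$
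The same bounds hold for $r-f$, with the weight $W$ in the second norm. Summing over $\lambda$, we get
$$\|p\|_\infty+\|r\|_\infty\lesssim\epsilon_2T^{-1/2}. \tag{7.4}$$

By (2.4), (6.1) and $\|u\|_2\lesssim\epsilon$,
$$\|Wz_\lambda\|_2\lesssim\lambda^{0-}\epsilon_2\min\{1,\lambda^{1-\theta}T^\kappa\}.$$
The first alternative gives $\|Wr\|_2\lesssim\epsilon_2T^{0+}$. The second, together with Lemma 3.2, gives
$$\|Wq\|_2\lesssim\|WP_{\le\mu_0}q\|_2+\sum\lambda^{-1}\big(\|Wz_\lambda\|_2+\|Wu_\lambda^b\|_2\big)\lesssim\epsilon_2T^{1/2+\kappa/2}.$$
This improves (2.2). ∎

### 7.3. Proof of Theorem 2

Fix $R<\infty$. Let $X(q)$ be the least $\epsilon_1$ for which (2.2) and (2.3) hold; this is a norm.

Suppose that $\ddot q+\omega^2q=\Phi$, with $\Phi$ supported in $|t|\le2R$. For $|t|\ge2R$ the solution is a free wave with data in $\ell^{2,1}$. For such a wave, $\|LP_\lambda u\|_2\lesssim\lambda^{-1/2}$ and $\hat u$ is bounded. Also $E_\lambda$ and $z_\lambda-P_\lambda u$ decay rapidly in time for $\lambda\ge\langle t\rangle^{-1+\eta/2}$. Lemma 3.4, the proof of (3.4) and the summations in Section 7.2 then give
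$$X(q)\lesssim_R\|(q,p)(0)\|_{\ell^{2,1}}+\sup_t\|\Phi\|_{\ell^{2,1}}.$$

Now let $q^\varsigma$ solve (2.1) with data $\varsigma(q,p)(0)$, for $\varsigma\in[0,1]$. Applying the last bound to differences shows that $X(q^\varsigma)$ is finite and continuous in $\varsigma$. It vanishes at $\varsigma=0$. By Proposition 2.1 and continuity, $X(q^1)\lesssim\epsilon$, uniformly in $R$.

This solution agrees with the solution of (1.2) for $|t|\le R$. Letting $R\to\infty$ and using Fatou's lemma, we see that the solution of (1.2) satisfies (2.2) and (2.3) with $\epsilon_1=C\epsilon$. All of the above therefore applies with $\psi=1$, and (7.4) gives (1.3).

The phase in Proposition 7.1 does not depend on $\lambda$. Hence $|\hat z(t,\xi)|$ converges locally uniformly on $(0,2\pi)$ to a continuous limit $U$. By (7.2), it is dominated by $C\epsilon|\xi|^{-1/4}$. Together with (7.3), this gives the first limit in (1.4). Since $\|r\|_\infty\to0$, we also get
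$$\int U^2=2\pi\lim\|u\|_2^2=4\pi\mathcal E.$$

Next we sum Lemma 3.4 over $\lambda$. The errors add up to $O(\epsilon t^{-3/4+\kappa})$. With (7.3), this gives the second limit in (1.4). The convergence is uniform in $x$, because $|\hat z|^2/|\omega''|\lesssim\epsilon^2|\xi|^{1/2-}$.

Finally, if $\epsilon>0$ then $\mathcal E>0$. So $|\gamma_\lambda|$ has a nonzero limit for some $\lambda$. By Lemma 3.4 and (3.3), $\|P_\lambda u\|_\infty\gtrsim t^{-1/2}$ for large $t$. Since $\|P_\lambda u\|_\infty\lesssim_\lambda\|p\|_\infty+\|r\|_\infty$, the decay rate is sharp. ∎
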